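\documentclass[12pt]{article}
\usepackage{latexsym,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{result}[theorem]{Result}
\newcommand{\Prf}{\noindent{\bf Proof}.\quad }
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\title{A power saving for caps in projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

A {\em cap} of the projective space $PG(r,q)$ is a set of points meeting every line at most twice, and $m_2(r,q)$ stands for the size of a largest cap. The packing problem, which goes back to Bose \cite{Bose}, asks how large this number is. Projection from a point of the cap shows that $m_2(r,q)=O(q^{r-1})$. Conics and ovoids attain this order when $r=2$ and $r=3$, and it is a long--standing question whether the exponent $r-1$ remains correct in higher dimensions.

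We prove that in large dimension it does not, whatever the field.

\begin{theorem}\label{main}
There are absolute constants $\eps>0$ and $q_0$ such that
$$m_2(r,q)\leq q^{\,r-1-\eps}$$
for every $r\geq 5000$ and every prime power $q\geq q_0$.
\end{theorem}

Equivalently, in this range a $q$--ary linear code of redundancy $r+1$ and minimum distance at least $4$ has length at most $q^{r-1-\eps}$. We have not computed $\eps$ or tried to optimise the number $5000$. The method says nothing about small dimensions such as $r=4$.

The starting point of this work is the paper of Cossidente and King \cite{CK}. They looked for caps among the orbits of groups with two orbits on points, and excluded many candidates by playing the size of a cap against the number of its chords through a point. We too begin with a bound on the number of chords through a point, but we assume no group. The classical information on sizes is as follows.

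\begin{result}\cite[Theorem 27.3.1]{HT}
If $q>2$, then $m_2(3,q)=q^2+1$, and $m_2(r,q)\leq q^{r-1}$ for all $r\geq 4$.
\end{result}

There are many refinements of this bound; see \cite{Hill,Thas} and the surveys \cite{BE2,HT2}. For fixed $r$ they still have order $q^{r-1}$, while products of ovoids give caps with about $q^{\lfloor 2r/3\rfloor}$ points. The Fourier--analytic bounds of \cite{Mesh,BE1} are effective when $r$ is large compared with $q$. The closest earlier result is that of Ellenberg and Gijswijt \cite{EG}, which builds on \cite{CLP}. It saves a power of $q$ when the characteristic $p$ is fixed and $r$ is large in terms of $p$, but for fixed $r$ and large $p$ it is weaker than $q^{r-1}$. This is inherent in a method that uses only one linear equation. For example, when $q$ is prime, Behrend's construction \cite{Beh} gives $q^{r-o(1)}$ points of $AG(r,q)$ with no three in arithmetic progression. To our knowledge, no power saving was known in any fixed dimension as $q$ runs through the primes.

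In Sections 2 and 3 we show that the vectors of a cap with $q^{r-1-o(1)}$ points include a large set which is dual, in the sense of Fourier analysis, to an approximate group $U$. This part follows ideas of Bateman and Katz \cite{BK} on additively non--smoothing sets (see also \cite{BS}). We need a version that keeps track of the cap, so we prove it in full. In Section 5 we deduce that many elements of $GF(q)$ are roots of quadratics whose coefficients lie, essentially, in $U$. Section 4 shows that this forces much of $U$ into a subspace of bounded dimension, and this will be a contradiction. There we use the polynomial method in the form developed for the Kakeya and joints problems \cite{Dvir,GK,KSS,Qui}.

For a cap $\bar K$ of $PG(r,q)$, let $K$ be the set of non--zero vectors of $V=V(r+1,q)$ that represent its points. Only the following properties of a cap are used.

\begin{lemma}\label{chords}
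{\rm (i)} If $a_1x_1+a_2x_2+a_3x_3=0$ with $x_i\in K$ and $a_i\in GF(q)^*$, then $x_1,x_2,x_3$ are proportional.

{\rm (ii)} If $x\neq 0$, then $y+z=x$ has at most $|\bar K|+q$ solutions $(y,z)\in K^2$.
\end{lemma}

\Prf In (i), two of the vectors are proportional because $\bar K$ is a cap, and hence all three are. In (ii), at most $q$ solutions have $y$ and $z$ proportional. The others come from chords through $\langle x\rangle$ whose end points differ from $\langle x\rangle$. Each such chord gives two solutions, and no two of these chords share an end point.
\qed

For a subset $U$ of an abelian group, $kU$ denotes the sum of $k$ copies of $U$. A finite set $U$ is an {\em $M$--approximate group} if $0\in U=-U$ and $2U$ is covered by $M$ translates of $U$. The one substantial theorem that we quote is the asymmetric Balog--Szemer\'edi--Gowers theorem.

\begin{result}\cite[Theorem 2.35]{TV}\label{bsg}
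For each $\eps>0$ there is a constant $c$ with the following property. Let $X,Y$ be finite non--empty subsets of an abelian group with $|X|\leq L|Y|$, where $L\geq 10$. Suppose that $x+y=x'+y'$ has at least $2\alpha|X||Y|^2$ solutions with $x,x'\in X$ and $y,y'\in Y$, where $0<\alpha\leq 1$. Put $M=c\alpha^{-c}L^{\eps}$. Then there are an $M$--approximate group $U$ and a set $Z$ such that
$$|U|\geq |Y|/M,\qquad |Z||U|\leq M|X|,\qquad |X\cap(Z+U)|\geq |X|/M.$$
\end{result}

Averaging over the $5000$--dimensional subspaces of $PG(r,q)$ gives $m_2(r,q)\leq 2q^{r-5000}m_2(5000,q)$. Hence it is enough to treat $r=5000$, and from now on we suppose that the theorem is false for this $r$. Then for an infinite set of prime powers $q$ there are caps with $|\bar K|\geq q^{r-1-o(1)}$.

To avoid repeated passage to subsequences, we choose a non--principal ultrafilter on this set of prime powers. Objects may depend on $q$ unless they are called {\em fixed}, and every assertion is meant to hold for a set of $q$ in the ultrafilter. We write
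\begin{center}
$a\lesssim b$ if $a\leq q^{\eps}b$ for every fixed $\eps>0$,\\
$a\ll b$ if $a\leq q^{-\eps}b$ for some fixed $\eps>0$,
\end{center}
and $a\approx b$ if $a\lesssim b\lesssim a$. For $b>0$, exactly one of $a\ll b$ and $a\gtrsim b$ holds. Estimates for all members of a family are uniform, since they apply to the worst member for each $q$.

We often {\em let $\eps$ tend to zero}, in the following sense. Suppose that, for each fixed $\eps>0$, there are objects satisfying certain inequalities up to factors $q^{O(\eps)}$. Then there are objects satisfying them in the sense of $\lesssim$: for each $q$, use the least $\eps\in\{1,1/2,\dots,1/q\}$ for which such objects exist.

An {\em approximate group} is an $M$--approximate group with $M\lesssim 1$. If $U$ is one and $k$ is fixed, then so are $kU$, the Cartesian power $U^k$, every homomorphic image of $U$, and $U+\{0,\pm\chi\}$ for every $\chi$. Covering $kU$ by translates of $U$, we see that for every subgroup $W$
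\begin{equation}\label{coset}
|kU\cap(\chi+W)|\lesssim |2U\cap W|.
\end{equation}

\section{The spectrum of a large cap}

Let $\psi$ be a non--trivial additive character of $GF(q)$. For $\xi$ in the dual space $V^*$, put $e_\xi(x)=\psi(\xi(x))$. A function has {\em spectrum in} $B$ if it is a linear combination of the $e_\xi$ with $\xi\in B$. The symbol $\E$ denotes an average, over $V$ unless otherwise indicated. Norms and convolutions on the dual space use counting measure. Put
$$\delta=|K|/|V|\gtrsim 1/q,\qquad f(\xi)=\E_{x\in K}\,e_\xi(x),\qquad \|\phi\|_K=(\E\,1_K|\phi|^4)^{1/4}.$$
The function $f$ is real and even, and $\sum f(\xi)^2=1/\delta$.

\begin{lemma}\label{spec}
Let $\Delta=\{\xi: f(\xi)\leq-\delta/2\}$. Then $|\Delta|\approx q^3$ and $\|\sum_{\xi\in\Delta}e_\xi\|_K^4\gtrsim q^4|\Delta|$. Moreover $\|1_\Delta*u\|_2\lesssim q^2\|u\|_2$ for every non--negative function $u$ on $V^*$ whose support has at most $q^{100}$ elements.
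\end{lemma}

\Prf If $\xi\neq0$ and the hyperplane $\xi=0$ contains $n$ points of $\bar K$, then
$$f(\xi)=\frac{qn-|\bar K|}{(q-1)|\bar K|}\geq-\frac1{q-1}.$$
By Lemma \ref{chords}(i), the equation $x+y+z=0$ has at most $q|K|$ solutions in $K$, so $\sum f(\xi)^3\leq q|V|/|K|^2=o(1)$. The term $\xi=0$ of this sum is $1$, and the negative terms outside $\Delta$ add up to at least $-1/2$. Thus $\sum_\Delta|f|^3\geq 1/2-o(1)$, whence $|\Delta|\gtrsim q^3$. Also $|\Delta|\leq4\delta^{-3}\lesssim q^3$. The mean of $\sum_\Delta e_\xi$ on $K$ is at most $-\delta|\Delta|/2$, and H\"older's inequality gives the second assertion.

Put $\rho=\sum f(\xi)^2e_\xi$ and $\check u=\sum u(\xi)e_\xi$. Then $\rho(x)$ is $|V|/|K|^2$ times the number of solutions of $y+z=x$ in $K$. So $\rho(0)=1/\delta$, and $0\leq\rho(x)\lesssim1$ for $x\neq0$ by Lemma \ref{chords}(ii). Therefore
$$\|f^2*u\|_2^2=\E\,\rho^2|\check u|^2\lesssim\|u\|_2^2+q^2\|u\|_1^2/|V|\lesssim\|u\|_2^2 .$$
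Since $1_\Delta\lesssim q^2f^2$, the last assertion follows.
\qed

\section{From the spectrum to an approximate group}

\subsection{Active sets}

\begin{defin}
A non--empty set $B\subseteq V^*$ is {\em tame} if $|B|\lesssim q^3$ and $1_B\lesssim1_\Delta*\mu$ for some probability measure $\mu$ on $V^*$. A tame set $B$ is {\em active} if there is a function $\phi=\sum_{\xi\in B}c(\xi)e_\xi$, with all $|c(\xi)|\leq1$, such that $\|\phi\|_K^4\gtrsim q^4|B|$. We call $\phi$ a {\em witness}, and for $X\subseteq B$ we write $\phi_X=\sum_{\xi\in X}c(\xi)e_\xi$.
\end{defin}

The set $\Delta$ is active. If $B$ is tame, then so are $-B$ and all non--empty subsets of $B$. Let $R(s)=R_B(s)$ be the number of pairs $(a,b)\in B^2$ with $a-b=s$. Lemma \ref{spec} gives
\begin{equation}\label{op}
\|1_B*u\|_2\lesssim q^2\|u\|_2,\qquad \|R*u\|_2\lesssim q^4\|u\|_2
\end{equation}
for all $u\geq0$ with support of size at most $q^{90}$, which covers every $u$ used below. In particular, for $X,Y\subseteq B$,
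\begin{equation}\label{XY}
\sum_{a\in X,\,b\in Y}R(a-b)\lesssim q^4\sqrt{|X||Y|}.
\end{equation}
Also, if $\phi$ has spectrum in $B$ and coefficients of modulus at most $1$, then
\begin{equation}\label{mom}
\E|\phi|^4\leq\|R\|_2^2\lesssim q^4|B|,\qquad \E|\phi|^8\leq\|R*R\|_2^2\lesssim q^{12}|B|.
\end{equation}
Thus $\|R\|_2^2\approx q^4|B|$ when $B$ is active.

The {\em level} $\lambda=\lambda(B)$ of an active set is the infimum of the fixed numbers $\nu$ for which $\sum_{s:\,R(s)\leq q^\nu}R(s)^2\gtrsim q^4|B|$. As $R\leq|B|$ and $\sum R(s)=|B|^2$, we have
\begin{equation}\label{size}
|B|\gtrsim q^{\lambda},\qquad |B|\gtrsim q^{4-\lambda}.
\end{equation}
For fixed $\kappa>0$ we call $s$ {\em $\kappa$--rare} if $R(s)\leq q^{\lambda-\kappa}$.

\begin{lemma}\label{level}
Let $B$ be active, of level $\lambda$, and let $\kappa>0$ be fixed.

{\rm (i)} There is a set $D=-D$ on which $R\approx q^\lambda$, such that the number of pairs in $B^2$ with difference in $D$ is $\approx q^{4-\lambda}|B|$.

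{\rm (ii)} The number of pairs in $B^2$ whose difference is not $\kappa$--rare is $\lesssim q^{4-\lambda+\kappa}|B|$.

{\rm (iii)} For $k=2,3$, the sum of the $k$--fold convolution $R^{*k}(a-b)$ over the pairs $(a,b)\in B^2$ with $\kappa$--rare difference is $\ll q^{4k}|B|$.
\end{lemma}

\Prf Letting $\nu$ decrease to $\lambda$, we obtain a set of differences on which $R\lesssim q^\lambda$ and $\sum R^2\gtrsim q^4|B|$. One dyadic range of values of $R$ still contributes $\gtrsim q^4|B|$, and by the definition of $\lambda$ these values are $\gtrsim q^\lambda$. Together with (\ref{XY}) this gives (i). Part (ii) follows from (\ref{XY}). The sum in (iii) is $\sum R(s)R^{*k}(s)$, taken over the rare $s$. Apply the Cauchy--Schwarz inequality, noting that $\sum R(s)^2\ll q^4|B|$ over the rare $s$, and that $\|R^{*k}\|_2\lesssim q^{4k-2}|B|^{1/2}$ by (\ref{op}).
\qed

\subsection{Blocks}

A non--empty subset $X$ of a tame set $B$ is an {\em $\eps$--block} of $B$ if for each $a\in X$ there are at least $q^{-\eps}|X|$ elements $a'\in X$ with $R_B(a-a')\geq q^{4-\eps}/|X|$. We call these elements the {\em partners} of $a$.

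\begin{lemma}\label{block}
An active set $B$ of level $\lambda$ has a subset of size $\approx q^{4-\lambda}$ that is an $\eps$--block for every fixed $\eps>0$.
\end{lemma}

\Prf Put $d=q^{4-\lambda}$, and join $a,b\in B$ when $a-b\in D$. This graph has $\approx d|B|$ edges. For fixed $\eps>0$, there are $\lesssim q^{-\eps}|B|$ vertices of degree greater than $q^\eps d$, and by (\ref{XY}) they lie on $\ll d|B|$ edges. Letting $\eps$ tend to zero, we pass to a subgraph with $\approx d|B|$ edges and all degrees $\lesssim d$.

This subgraph has $\gtrsim d^2|B|$ walks of length two, and the number from $a$ to $b$ is $\lesssim q^{-2\lambda}R^{*2}(a-b)$. By Lemma \ref{level}(ii) and (iii), for each fixed $\kappa>0$ at least half of these walks have their ends in a set of $\lesssim q^\kappa d|B|$ pairs. By the Cauchy--Schwarz inequality there are $\gtrsim d^3|B|$ closed walks of length four. So some edge $ab$ begins $\gtrsim d^2$ of them. The neighbours of $a$ and of $b$ then form a set of $\lesssim d$ vertices spanning $\gtrsim d^2$ edges. This set contains a subgraph of minimum degree $\gtrsim d$, whose vertex set is the required block.
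\qed

Let $\lambda^*$ be the supremum of the levels of all active sets. By (\ref{size}), every active set has size $\gtrsim q^{4-\lambda^*}$. We call an active set {\em minimal} if its size is $\approx q^{4-\lambda^*}$. By (\ref{size}) again, a minimal set has level $\lambda^*$ and size $\gtrsim q^2$.

\begin{lemma}\label{minimal}
Minimal sets exist.
\end{lemma}

\Prf Fix $\kappa>0$, and take an active set $B$ of level $\lambda>\lambda^*-\kappa$, with witness $\phi$. We shall find a block of $B$ that is nearly active.

For fixed $\eps>0$, take a maximal family of disjoint $\eps$--blocks of $B$ of size at least $q^{4-\lambda^*-\eps}$. By Lemma \ref{block}, the uncovered part $B_0$ is not active, so $\|\phi_{B_0}\|_K\leq\frac12\|\phi\|_K$. Let $\eps$ tend to zero, and sort the blocks into dyadic classes by size. One class $X_1,X_2,\dots$ has sizes between $d$ and $2d$, where $d\gtrsim q^{4-\lambda^*}$, and satisfies
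$$\|\phi'\|_K^4\gtrsim q^4|B|,\qquad\mbox{where }\ \phi'=\sum_j\phi_j,\quad\phi_j=\phi_{X_j}.$$
By (\ref{mom}) these blocks cover $\gtrsim|B|$ elements. So there are $\gtrsim d|B|$ pairs of partners, each with $R\gtrsim q^4/d$. By (\ref{XY}), at least half of them have $R\approx q^4/d$. The definition of the level now gives $q^\lambda\lesssim q^4/d$. Hence
\begin{equation}\label{dd}
q^{4-\lambda-\kappa}\lesssim d\lesssim q^{4-\lambda^*+\kappa}.
\end{equation}

Write $i\sim j$ if $\sum_{a\in X_i,\,b\in X_j}R(a-b)\geq q^{4-3\kappa}d$. By (\ref{XY}), each $i$ is related to $\lesssim q^{6\kappa}$ indices $j$. Call $(a,b)\in X_i\times X_j$ {\em far} if $i\not\sim j$, and let $\Theta$ be the sum of $R(a-b)$ over the far pairs. We claim that
\begin{equation}\label{far}
\Theta\ll q^4|B|.
\end{equation}
For a far pair $(a',b')$, let $m(a',b')$ be the sum of $R(a-b)$ over the partners $a$ of $a'$ and $b$ of $b'$. Then
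$$\sum m(a',b')\gtrsim d^2\Theta,\qquad m(a',b')\leq q^{4-3\kappa}d,\qquad m(a',b')\lesssim d^2q^{-8}R^{*3}(a'-b').$$
By the third estimate and Lemma \ref{level}(iii), the pairs with $\kappa$--rare difference contribute $\ll d^2q^4|B|$ to $\sum m$. By Lemma \ref{level}(ii) and (\ref{dd}), there are $\lesssim q^{2\kappa}d|B|$ other pairs, and by the second estimate they contribute $\lesssim d^2q^{4-\kappa}|B|$. This proves (\ref{far}).

Now write
$$|\phi'|^4=\sum_{i\sim j\sim k\sim l}\phi_i\bar\phi_j\phi_k\bar\phi_l+g.$$
By the inequality of the means, the sum has modulus $\lesssim q^{18\kappa}\sum_j|\phi_j|^4$. Let $R'(s)$ count the far pairs with difference $s$, so that $\|R'\|_2^2\leq\Theta$. The Fourier coefficients of $g$ are bounded in modulus by $3R*R'$. Hence (\ref{op}) and (\ref{far}) give $\E|g|^2\ll q^{12}|B|$.

Let $K'$ be the part of $K$ on which $|\phi'|^2\geq\|\phi'\|_K^4/(2|B|)$. Since $\E|\phi'|^2\leq|B|$, we have $\E\,1_{K'}|\phi'|^4\gtrsim q^4|B|$ and $\E\,1_{K'}\lesssim q^{-4}|B|$. By the Cauchy--Schwarz inequality, $\E\,1_{K'}|g|\ll q^4|B|$. Therefore $\sum_j\|\phi_j\|_K^4\gtrsim q^{4-18\kappa}|B|$, and some $j$ has
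$$\|\phi_j\|_K^4\gtrsim q^{4-18\kappa}|X_j|,\qquad |X_j|\lesssim q^{4-\lambda^*+\kappa}.$$
The set $X_j$ is tame. Letting $\kappa$ tend to zero gives a minimal set.
\qed

\subsection{The structure of a minimal set}

\begin{lemma}\label{periodic}
There are a minimal set $B$ and an approximate group $U\subseteq V^*$ such that $|B||U|\gtrsim q^4$ and $B+U$ is tame.
\end{lemma}

\Prf We first show that for every minimal set $B$ there are a subset $X$ and an approximate group $U$ with
\begin{equation}\label{per}
|X|\gtrsim|B|,\qquad |U|\gtrsim q^{\lambda^*},\qquad |X\cap(a+2U)|\gtrsim|U|\ \mbox{ for all }a\in X.
\end{equation}
Take $D$ from Lemma \ref{level}, so that $|D|\lesssim q^{-4}|B|^3$. In the manner of Katz and Koester \cite{KK}, put $B_s=B\cap(B+s)$ and $D_s=D\cap(D-s)$. Let $n_s$ be the number of pairs $(a,b)\in B_s\times B$ with $b-a\in D_s$. Thus $n_s$ counts the walks $a,b,a-s$ in the graph that $D$ defines on $B$. This graph has $\gtrsim|B|^2$ edges, so $\sum n_s\gtrsim|B|^3$. By Lemma \ref{level}(iii), this remains true when the $\kappa$--rare $s$ are omitted. On the other hand, by (\ref{op}),
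$$\sum_s|B_s|(|B|+|D_s|)=|B|^3+\|1_B*1_D\|_2^2\lesssim|B|^3.$$
Letting $\kappa$ tend to zero, we find $s$ with $|B_s|\gtrsim q^{\lambda^*}$ and $n_s\gtrsim|B_s|(|B|+|D_s|)$. The equation $b-a=b'-a'$ then has at least $n_s^2/|D_s|\gtrsim|B||B_s|^2$ solutions with $b,b'\in B$ and $a,a'\in B_s$.

Apply Result \ref{bsg} to $B$ and $B_s$ with $L=q^4$, and let $\eps$ tend to zero. We obtain an approximate group $U$ and a set $Z$ with $|U|\gtrsim q^{\lambda^*}$ and $|B\cap(Z+U)|\gtrsim|B|\gtrsim|Z||U|$. Let $X$ be the union of those sets $B\cap(z+U)$, $z\in Z$, that have at least $|B\cap(Z+U)|/(2|Z|)$ elements. Then (\ref{per}) holds.

Now take a minimal set $B$, with witness $\phi$, and fix $\eps>0$. Choose a maximal family of disjoint subsets $X$ of $B$, each satisfying (\ref{per}) up to factors $q^\eps$ for some $q^\eps$--approximate group. The family has at most $q^\eps$ members. The uncovered part is not active, for otherwise it would be minimal and would contain another such subset. So some member has $\|\phi_X\|_K^4\gtrsim q^{4-4\eps}|B|$. Letting $\eps$ tend to zero, we obtain a minimal set $X$ satisfying (\ref{per}). If $\mu$ is the uniform probability measure on $3U$, then (\ref{per}) gives $1_{X+U}\lesssim1_X*\mu$. Hence $|X+U|\lesssim|X|$ and $X+U$ is tame, so $X$ is the set required.
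\qed

\begin{defin}
Let $A$ be a non--empty subset of a vector space $V_0$ over $GF(q)$, and let $U$ be an approximate group in $V_0^*$. We say that $A$ is {\em matched} with $U$ if there is a function $w$ on $V_0$, with spectrum in $U$, such that $|w|\geq1$ on $A$ and $\E_{x\in V_0}|w(x)|^2\lesssim|A|/|V_0|$.
\end{defin}

For example, a dense subset of a coset of an additive subgroup is matched with the annihilator of that subgroup.

\begin{lemma}\label{matched}
Some subset of $K$ is matched with an approximate group $U\subseteq V^*$ of size $|U|\lesssim q^2$.
\end{lemma}

\Prf Take $B$ and $U$ from Lemma \ref{periodic}, and a witness $\phi$ for $B$. Put $w_y(x)=\E_{h\in U}\,e_h(x-y)$. Then $|w_y|\leq1$, $\E|w_y|^2=1/|U|$ and $\E|w_y|^4\geq1/|2U|$. The Fourier coefficients $c_y(\xi)$ of $\phi w_y$ have modulus at most $1$ and vanish outside $B+U$. Averaging over $y\in V$ gives
$$\E_y\|\phi w_y\|_K^4\gtrsim q^4|B|/|U|,\qquad \E_y\|c_y\|_2^2\leq|B|/|U|.$$
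So there is $y$ with $\|\phi w_y\|_K^4\gtrsim q^4\|c_y\|_2^2>0$.

The coefficients smaller than $q^{-10}\max|c_y|$ have a negligible effect on this inequality. Splitting the others dyadically, we find $\sigma\leq1$ such that the part $\phi''$ of $\phi w_y$ with spectrum in $B'=\{\xi:\sigma/2<|c_y(\xi)|\leq\sigma\}$ satisfies
$$\|\phi''/\sigma\|_K^4\gtrsim\sigma^{-2}q^4|B'|>0.$$
The set $B'$ is tame, being contained in $B+U$. Hence $B'$ is active, and $\sigma\gtrsim1$ by (\ref{mom}). Since $B$ is minimal, $|B'|\gtrsim|B|$. Thus $\|c_y\|_2^2\gtrsim|B|$, and $\|\phi w_y\|_K^4\gtrsim q^4|B|$. The Cauchy--Schwarz inequality and the bound on $\E|\phi|^8$ in (\ref{mom}) now give
$$1/|U|\ \geq\ \E\,1_K|w_y|^8\ \gtrsim\ q^{-4}|B|\ \gtrsim\ 1/|U|.$$
In particular $|U|\lesssim q^4/|B|\lesssim q^2$. Put $\theta=|U|\,\E\,1_K|w_y|^8\approx1$ and $A=\{x\in K:|w_y(x)|^6\geq\theta/2\}$. The rest of $K$ contributes at most $\theta/(2|U|)$ to $\E\,1_K|w_y|^8$, so $|A|/|V|\geq\theta/(2|U|)$. The function $(\theta/2)^{-1/6}w_y$ shows that $A$ is matched with $U$.
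\qed

\section{Quadratics over an approximate group}

This section does not involve the cap. Let $E$ be a vector space of bounded dimension over $GF(q)$, and let $U\subseteq E$ be an approximate group with $|U|\lesssim q^2$. A {\em quadratic over $U$} is a polynomial $\zeta_0+\zeta_1X+\zeta_2X^2$ with $\zeta_0,\zeta_1,\zeta_2\in U$, any of which may be zero. We say that something holds for {\em many} $t$ if it holds for $\gtrsim q$ elements $t$ of $GF(q)$. A polynomial has {\em low degree} if its degree is $\ll q$.

\begin{lemma}\label{tangent}
Suppose that for many $t$ we are given a quadratic $P_t$ over $U$ with $P_t(t)=0$. Then there is a subspace of $E$ of dimension at most $342$ that contains the derivative $v_t=P_t'(t)$ for many of these $t$.
\end{lemma}

\Prf Choose $w_1,\dots,w_n\in E[X]$ of low degree, with $n$ as small as possible, such that $v_t\in\langle w_1(t),\dots,w_n(t)\rangle$ for many $t$. Let $T$ be the set of these $t$, with $0$ removed. The choice of $n$ has the following consequence.

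\medskip\noindent
$(*)$ {\em If $c\in E^*[X]$ has low degree and $c(t)\cdot v_t=0$ for many $t\in T$, then $c\cdot w_i$ is the zero polynomial for every $i$.}

\medskip\noindent
Indeed, suppose that $c\cdot w_n\neq0$. Apart from the roots of this polynomial, each of the $t$ in question has $v_t$ in the span of the values at $t$ of $(c\cdot w_n)w_i-(c\cdot w_i)w_n$, $i<n$. This contradicts the choice of $n$.

It suffices to show that the coefficients of the $w_i$ span a space of dimension at most $342$. Suppose not. With $b$ one more than the largest degree of the $w_i$, the polynomial $w=\sum X^{(i-1)b}w_i$ has low degree, and its coefficients span the same space. So there is a linear map $\pi:E\to GF(q)^{343}$ such that the coordinates of $\pi w$ are linearly independent polynomials. After a change of basis they have distinct degrees $d_1,\dots,d_{343}$.

\medskip\noindent
{\bf The choice of dilations.}
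For $\alpha,\beta,\gamma\in(GF(q)^*)^7$ and $I=(i,j,k)\in\{1,\dots,7\}^3$, put $s_I=\alpha_i\beta_j\gamma_k$. Consider the determinant of the $343$ vectors $\pi w(s_IX)$. Its coefficient of $X^{d_1+\dots+d_{343}}$ is a non--zero multiple of $\det(s_I^{d_l})_{I,l}$, a polynomial of low degree in $\alpha,\beta,\gamma$. This polynomial is not zero. To see this, substitute $\alpha_i=Z^i$, $\beta_j=Z^{7j}$, $\gamma_k=Z^{49k}$. The $s_I$ become distinct powers of $Z$, and by the rearrangement inequality exactly one term of the determinant has largest degree. Hence the polynomial vanishes on a proportion $\ll1$ of all $(\alpha,\beta,\gamma)$.

For each $t\neq0$, three applications of H\"older's inequality show that the proportion of $(\alpha,\beta,\gamma)$ with $s_It\in T$ for all $I$ is at least $(|T|/(q-1))^{343}\gtrsim1$. We may therefore choose $\alpha,\beta,\gamma$ such that the vectors $\pi w(s_IX)$ form a basis of $GF(q)(X)^{343}$, and such that
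$$T'=\{t:s_It\in T\mbox{ for all }I\}$$
has $\gtrsim q$ elements.

\medskip\noindent
{\bf A small family of curves.}
Let $\mathcal Q$ be the set of polynomials $Q_0+Q_1X+Q_2X^2$ with
$$Q_0\in\sum_{j,k}\beta_j^{-1}\gamma_k^{-2}\cdot\pi U,\qquad Q_1\in\sum_{i,k}\alpha_i\gamma_k^{-1}\cdot\pi U,\qquad Q_2\in\sum_{i,j}\alpha_i^2\beta_j\cdot\pi U,$$
where the dot denotes multiplication by a scalar. This set is a homomorphic image of $U^{147}$, so $|2\mathcal Q|\lesssim|\mathcal Q|\lesssim q^{294}$. For $t\in T'$ and $I=(i,j,k)$, the polynomial
$$S_{I,t}(X)=\beta_j^{-1}\gamma_k^{-2}\,\pi P_{s_It}(s_IX)$$
belongs to $\mathcal Q$. It vanishes at $t$, and its derivative there is $\pi v_{s_It}$ times a non--zero scalar. We add an index $I=0$, with $S_{0,t}=0$, and call $Q+S_{I,t}\in2\mathcal Q$ the {\em $I$--th curve} of the pair $(Q,t)\in\mathcal Q\times T'$.

Put $m=|\mathcal Q||T'|/(688|2\mathcal Q|)\gtrsim q$. Whenever, for some $I$, a polynomial is the $I$--th curve of fewer than $m$ surviving pairs, delete those pairs. At most $344\,m|2\mathcal Q|$ pairs are deleted in all, so a non--empty set $\mathcal Z$ of pairs survives. Pairs with the same $I$--th curve have different values of $t$. So the graph of each curve of a pair in $\mathcal Z$ contains at least $m$ points of the set
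$$J=\{(t,Q(t)):(Q,t)\in\mathcal Z\}\subseteq GF(q)^{344}.$$

\medskip\noindent
{\bf A polynomial vanishing on $J$.}
Let $G(X,Y)$, where $Y=(Y_1,\dots,Y_{343})$, be a non--zero polynomial over $GF(q)$ of least degree vanishing on $J$. Since $|J|\lesssim q^{295}$, counting monomials gives $\deg G\lesssim q^{295/344}$. Thus $2\deg G<m$, and $G(X,Q(X)+S_{I,t}(X))$ is the zero polynomial for all $(Q,t)\in\mathcal Z$ and all $I$. Differentiating at $X=t$, and comparing each $I\neq0$ with $I=0$, we obtain
\begin{equation}\label{grad}
\partial_XG+\nabla_YG\cdot Q'(t)=0,\qquad \nabla_YG\cdot\pi v_{s_It}=0\quad(I\neq0)
\end{equation}
at the point $(t,Q(t))$.

Suppose that $\nabla_YG$ vanishes on $J$. Then so does $\partial_XG$, and by the choice of $G$ all its partial derivatives are zero. It follows that $G$ is a $p$--th power, $p$ being the characteristic, and this again contradicts the choice of $G$.

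So some $Q$ occurring in $\mathcal Z$ has $c(X)=\nabla_YG(X,Q(X))\neq0$. The polynomial $c$ has low degree, and $(Q,t)\in\mathcal Z$ for many $t$. For each $I\neq0$, (\ref{grad}) allows us to apply $(*)$ to $c(X/s_I)\circ\pi$. This gives $c(X)\cdot\pi w(s_IX)=0$. As the vectors $\pi w(s_IX)$ form a basis, $c=0$, a contradiction.
\qed

\begin{lemma}\label{roots}
Suppose that many $t$ are roots of non--zero quadratics over $U$. Then some subspace of $E$ of dimension at most $684$ contains $\gtrsim q^{1/3}$ elements of $U$.
\end{lemma}

\Prf For each such $t$ choose a non--zero quadratic $\zeta_0+\zeta_1X+\zeta_2X^2$ over $U$ with root $t$. By Lemma \ref{tangent}, a subspace $W_1$ of dimension at most $342$ contains $\zeta_1+2t\zeta_2$ for many $t$. For these $t$ we apply the lemma again, in $E/W_1$. If $q$ is odd we use $\zeta_1+\zeta_2X$, which has the root $2t$ modulo $W_1$. If $q$ is even then $\zeta_1\in W_1$, and we use $\zeta_0+\zeta_2X$, which has the root $t^2$ modulo $W_1$. The maps $t\mapsto2t$ and $t\mapsto t^2$ are injective in the respective cases.

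We obtain a subspace $W_2\supseteq W_1$, of dimension at most $684$, that contains $\zeta_2$ for many $t$. For these $t$ it also contains $\zeta_1$ and $\zeta_0$. A non--zero quadratic has at most two roots, so $2|U\cap W_2|^3\gtrsim q$.
\qed

\section{The proof of Theorem \ref{main}}

\subsection{Restriction to an affine subspace}

By Lemma \ref{matched}, a set $A_0\subseteq K$ is matched with an approximate group $U_0$ of size $\lesssim q^2$, by means of a function $w_0$. Choose a subspace $W_0$ of $V^*$ that maximises $|2U_0\cap W_0|\,q^{-\dim W_0/2100}$. Comparison with the zero subspace shows that $\dim W_0\leq4200$. Let $V_0\subseteq V$ be the annihilator of $W_0$, let $E=V^*/W_0$ be its dual space, and let $U$ be the image of $U_0$ in $E$.

If $W=W_1/W_0$ is a subspace of $E$, then by (\ref{coset})
$$|2U\cap W|\,|2U_0\cap W_0|\leq|4U_0\cap W_1|\lesssim|2U_0\cap W_1|.$$
So $|2U\cap W|\lesssim q^{\dim W/2100}$. Since $684/2100<1/3$, Lemma \ref{roots} and (\ref{coset}) yield the following.

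\begin{lemma}\label{few}
For fixed $k$ and any $\chi,\chi'\in E$, the number of $t\in GF(q)$ that are roots of non--zero quadratics over $kU+\{0,\pm\chi\}+\{0,\pm\chi'\}$ is $\ll q$.
\end{lemma}

By averaging, there is a coset $y+V_0$ meeting $A_0$ on which the mean of $|w_0|^2$ is $\lesssim$ the density of $A_0$. So $A=(A_0-y)\cap V_0$ is matched with $U$, by means of $w(x)=w_0(x+y)$. From now on, averages are over $V_0$. Put $\delta_0=|A|/|V_0|$. Since $1\leq\max|w|^2\leq|U|\,\E|w|^2$, we have $\delta_0\gtrsim q^{-2}$.

For $\xi\in E$ put $f_A(\xi)=\E_{x\in A}\,e_\xi(x)$ and $F=|f_A|$. For $t\neq0,-1$ put $(a_1,a_2,a_3)=(1,t,-1-t)$. The equation $\sum a_ix_i=0$ is invariant under translation, so by Lemma \ref{chords}(i) it has at most $q|A|$ solutions in $A$. Therefore $0\leq\sum_\xi\prod_if_A(a_i\xi)\leq q/(\delta_0^2|V_0|)=o(1)$. The term $\xi=0$ is $1$, and hence
\begin{equation}\label{half}
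\sum_{\xi\neq0}F(a_1\xi)F(a_2\xi)F(a_3\xi)\geq\frac12\qquad\mbox{for every }t\neq0,-1.
\end{equation}

\subsection{The Fourier coefficients of $A$}

Let $Z\subseteq E$ be maximal subject to the sets $z+U$, $z\in Z$, being disjoint. Then $E=Z+2U$. Let $\omega(z)$ be the maximum of $F^2$ on $z+2U$.

\begin{lemma}\label{bessel}
$\sum_{z\in Z}\omega(z)\lesssim1$.
\end{lemma}

\Prf Call the sum $M$. Let the maximum $\omega(z)$ be attained at $\xi_z$, and put $\Phi=\sum_z\overline{f_A(\xi_z)}\,e_{\xi_z}$. The function $we_{\xi_z}$ has spectrum in $z+3U$, and each element of $E$ lies in at most $|4U|/|U|\lesssim1$ of these sets. So $\E|w\Phi|^2\lesssim M\,\E|w|^2\lesssim M\delta_0$. The mean of $\Phi$ on $A$ is $M$, and therefore $M^2\leq\delta_0^{-1}\E|w\Phi|^2\lesssim M$.
\qed

For $\{i,j,k\}=\{1,2,3\}$ with $j<k$, put $L_i(\zeta,\zeta')=a_i\zeta/a_j+a_i\zeta'/a_k$. Let $n_{i,t}(\chi)$ be the number of pairs $(\zeta,\zeta')\neq(0,0)$ in $2U\times2U$ with $L_i(\zeta,\zeta')\in\chi+6U$, and put
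$$N(t)=\sum_{i=1}^3\ \sum_{z,z'\in Z}\omega(z)\omega(z')\,n_{i,t}(z'-z).$$

\begin{lemma}\label{small}
Suppose that $N(t)\leq\sigma^2\leq1$. Then the terms of {\rm(\ref{half})} in which some factor is at most $\sigma$ have sum $\lesssim\sigma^{1/2}$.
\end{lemma}

\Prf We treat the terms whose first factor is at most $\sigma$, the other two cases being the same. Let $F_1$ equal $F$ where $F\leq\sigma$, and $0$ elsewhere, and let $F_2=F_3=F$. Put
$$G_i(\xi)=\max_{h\in U}F_i(\xi+h)^2,\qquad m_i(\xi)=\E_{h,h'\in U}\,G_i(\xi+L_i(h,h')).$$
Then $G_i\leq\sum_z\omega(z)1_{z+3U}$, so $\|m_i\|_1=\|G_i\|_1\lesssim|U|$ by Lemma \ref{bessel}.

In the sum $\sum_\xi\prod_iF_i(a_i\xi)$, replace $\xi$ by $\xi+h_1/a_1+h_2/a_2+h_3/a_3$ and average over $h_1,h_2,h_3\in U$. The $i$--th factor is at most $G_i(a_i\xi+L_i(h_j,h_k))^{1/2}$, which does not involve $h_i$. Two applications of the Cauchy--Schwarz inequality to the average, followed by H\"older's inequality, give
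\begin{equation}\label{lw}
\sum_\xi\prod_iF_i(a_i\xi)\leq\sum_\xi\prod_im_i(a_i\xi)^{1/2}\leq\big(\|m_1\|_2\|m_2\|_2\|m_3\|_1\big)^{1/2}.
\end{equation}
Expanding the square, we find
$$\|m_i\|_2^2\leq|U|^{-2}\sum_{\zeta,\zeta'\in2U}\ \sum_\xi G_i(\xi)G_i(\xi+L_i(\zeta,\zeta')).$$
For $\zeta=\zeta'=0$ the inner sum is $\lesssim|U|\max G_i$. By the bound $G_i\leq\sum_z\omega(z)1_{z+3U}$, the other inner sums add up to at most $|3U|N(t)$. So $\|m_1\|_2^2\lesssim\sigma^2/|U|$ and $\|m_2\|_2^2\lesssim1/|U|$. Substitution in (\ref{lw}) proves the lemma.
\qed

\begin{lemma}\label{N}
There are at least $q/2$ elements $t\neq0,-1$ with $N(t)\ll1$.
\end{lemma}

\Prf An equation $L_i(\zeta,\zeta')=\zeta''$ can be written as
$$a_ia_k\zeta+a_ia_j\zeta'-a_ja_k\zeta''=0.$$
In some order, the three products are the values at $t$ of $X$, $-1-X$ and $-X-X^2$, which are linearly independent over every field. So if $(\zeta,\zeta')\neq(0,0)$, then $t$ is a root of a non--zero quadratic whose coefficients are signed sums of some of $\zeta,\zeta',\zeta''$.

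Lemma \ref{few} now has two consequences. First, for each $\chi$, the number of $t$ with $n_{i,t}(\chi)\geq1$ is $\ll q$. Second, the number of $t$ for which $n_{i,t}(\chi)\geq2$ for some $i$ and some $\chi$ is $\ll q$, because subtracting two solutions eliminates $\chi$. By the first of these and Lemma \ref{bessel}, the sum of $N(t)$ over the remaining $t$ is $\ll q$. Markov's inequality completes the proof.
\qed

\subsection{The contradiction}

Let $t$ be one of the elements given by Lemma \ref{N}. For every sufficiently small fixed $\eps>0$, Lemma \ref{small} applies with $\sigma=q^{-\eps}$. So by (\ref{half}) there is $\xi\neq0$ such that both $F(\xi)$ and $F(t\xi)$ exceed $q^{-\eps}$. Letting $\eps$ tend to zero, we obtain $\sigma\approx1$ and, for at least $q/2$ values of $t$, a vector $\xi_t\neq0$ with $F(\xi_t)>\sigma$ and $F(t\xi_t)>\sigma$.

By Lemma \ref{bessel}, only $\lesssim1$ elements $z\in Z$ have $\omega(z)>\sigma^2$. Hence there are $z,z'\in Z$ such that $\xi_t\in z+2U$ and $t\xi_t\in z'+2U$ for many $t$. Each of these $t$ is a root of $-t\xi_t+\xi_tX$, a non--zero quadratic over $2U+\{0,\pm z\}+\{0,\pm z'\}$. This contradicts Lemma \ref{few}, and Theorem \ref{main} is proved.
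\qed

\noindent {\it AMS Mathematics Subject Classification: Primary 51E22; Secondary 11B30, 94B65}

\noindent {\it Keywords and Phrases: Caps, packing problem, approximate groups, polynomial method}

\end{document}
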